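\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\kk}{\mathbf{k}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Exact Dixmier traces of Hankel operators]{Exact Dixmier traces of Hankel operators from a Dirichlet principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an exact formula for the Dixmier trace of $|H_{\bar f}|^p$ in terms of the symbol $f$, for every $p>0$ and in general Lorentz ideals. For general symbols, such a formula was known for $p=2,4,6$, with two-sided estimates for the other exponents. Our formula comes from a Dirichlet principle: $\log\det(1+sH_{\bar f}^*H_{\bar f})$ is the least value of a conformally invariant energy of maps from the disc into hyperbolic three-space. We also obtain exact formulas for all Schatten norms and a necessary and sufficient condition for Weyl's law. Finally, we prove that restricting the symbol to disjoint simply connected subdomains decreases every partial sum of the squared singular values.
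\end{abstract}

\maketitle

\section{Introduction}

Dixmier traces \cite{Di} serve as the integral in Connes' quantized calculus \cite[Chapter IV]{C}. On the circle, the quantized differential of a holomorphic function $f$ is twice the adjoint of the Hankel operator $H_{\bar f}$. The $p$-dimensional volume which the calculus assigns to $f$ is therefore a multiple of $\Tr_\omega(|H_{\bar f}|^p)$. When $f$ is the Riemann map of a domain bounded by a quasi-Fuchsian limit set or a Julia set, this number is the constant relating the noncommutative integral to Hausdorff measure \cite{C,CSZ,CMSZ}, and those works leave it undetermined. We express it in terms of $f$ for all $p$, with no assumption of regularity or self-similarity.

Our starting point is the paper of Goffeng--Usachev \cite{GU}. Building on Peller's theorem \cite{Pe} and on work of Engli\v{s}--Zhang \cite{EZ} for $p=1$, they showed that the Dixmier trace is comparable to a generalized limit of Besov norms of $f$. For $p=2,4,6$ they obtained an equality, by means of the identity
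\begin{equation}\label{juw}
\Tr(|H_{\bar f}|^p)=c_p\int_{S^1\times S^1}\frac{|f(z)-f(w)|^p}{|z-w|^2}\dd\lambda(z)\dd\lambda(w)
\end{equation}
of Janson--Upmeier--Wallst\'en \cite{JUW}, where $\lambda$ is normalized arc length. It is proved in \cite{JUW} that no other exponent admits this identity. Exact results also exist for restricted classes, such as H\"older symbols with $p=2$ \cite{GG} and symbols with isolated logarithmic singularities \cite{PY}. For general $p$ and $f$, something has to take the place of the Besov norm.

The case $p=2$ indicates what to look for. With $\partial=\partial/\partial z$ and $\mathrm{d}A$ the area measure on the unit disc $\D$, it can be written as a Dirichlet principle:
$$\Tr(|H_{\bar f}|^2)=\frac1\pi\int_\D|f'|^2\dd A=\min_{v\in C_c^\infty(\D)}\frac1\pi\int_\D|f'+\partial v|^2\dd A.$$
We add one real unknown. For $s>0$, define
\begin{equation}\label{energy}
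E_f(s):=\inf_{\phi,v}\ \frac1\pi\int_\D\Big(|\partial\phi|^2+s\,\e^{2\phi}|f'+\partial v|^2\Big)\dd A,
\end{equation}
where $\phi\in C_c^\infty(\D)$ is real valued and $v\in C_c^\infty(\D)$ is complex valued. For $0<p<2$ we set
\begin{equation}\label{Nsmall}
N_{f,p}(t):=\frac{\sin(\pi p/2)}{\pi}\,E_f(t^{2/p}).
\end{equation}
For $p\geq2$ the energy may be infinite, and we remove the divergence by differentiating. With $f_r(z):=f(rz)$, $m:=\lfloor p/2\rfloor+1$ and $s=t^{2/p}$, we set
\begin{equation}\label{Nlarge}
N_{f,p}(t):=\frac{s^m}{\Gamma(1+p/2)\Gamma(m-p/2)}\lim_{r\nearrow1}\,(-1)^{m-1}E_{f_r}^{(m)}(s).
\end{equation}
We will see that the derivative exists and that the limit exists in $[0,\infty]$. No operator enters these definitions.

The main results are collected in the next theorem. We write $\mu_k(f)$ for the $k$th singular value of $H_{\bar f}$. The Lorentz ideal $\mathcal M_\psi$, its convexification $\mathcal M_\psi^{(p)}$, its separable part $\mathcal M_{\psi,0}$ and the traces $\Tr_{\omega,\psi}$ are recalled in Subsection \ref{ideals}.

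\begin{thm}\label{main}
Let $f\in BMOA$, let $p>0$, and let $\psi$ be as in Subsection \ref{ideals}.
\begin{enumerate}
\item[I)] For every $s>0$ it holds in $[0,\infty]$ that
$$\log\det(1+sH_{\bar f}^*H_{\bar f}):=\sum_k\log(1+s\mu_k(f)^2)=E_f(s).$$
\item[II)] Put $Q_{f,p}(t):=\int_0^tN_{f,p}(\tau)\tau^{-2}\dd\tau$. Then $\Tr(|H_{\bar f}|^p)=Q_{f,p}(\infty)$, and $H_{\bar f}\in\mathcal M_\psi^{(p)}$ if and only if $Q_{f,p}(t)=O(\psi(t))$ as $t\to\infty$. In that case
$$\Tr_{\omega,\psi}(|H_{\bar f}|^p)=\lim_{t\to\omega}\frac{Q_{f,p}(t)}{\psi(t)},\qquad
\mathrm d_{\mathcal M_\psi}(|H_{\bar f}|^p,\mathcal M_{\psi,0})=\limsup_{t\to\infty}\frac{Q_{f,p}(t)}{\psi(t)},$$
for every exponentiation invariant extended limit $\omega$.
\item[III)] For $c>0$, the Weyl law $k\mu_k(f)^p\to c$ holds if and only if $N_{f,p}(t)/t\to c$ as $t\to\infty$.
\item[IV)] If $Z_1,\dots,Z_l:\D\to\D$ are univalent with pairwise disjoint images, then for all $n_1,\dots,n_l\geq0$,
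$$\sum_{j=1}^l\sum_{k=1}^{n_j}\mu_k(f\circ Z_j)^2\leq\sum_{k=1}^{n_1+\dots+n_l}\mu_k(f)^2.$$
\end{enumerate}
\end{thm}

Part II) replaces the equivalences of \cite[Theorem 1.1]{GU} by equalities. For instance, in the setting of \cite{EZ} it reads
$$\Tr_\omega(|H_{\bar f}|)=\lim_{t\to\omega}\frac1{\pi\log t}\int_0^tE_f(\tau^2)\frac{\mathrm d\tau}{\tau^2}.$$
The formula is variational and not a closed expression. In return it is local and conformally invariant, and for $p<2$ every family of test functions gives a bound with an explicit constant. Part IV) is an analogue of Dirichlet bracketing for Hankel operators. It shows that the Dixmier trace is superadditive over subdomains for $p\geq2$, while part I) shows that it is subadditive for $p<2$.

Several ingredients of part I) have a history. The integral in \eqref{energy} is the Wess--Zumino--Witten action with target hyperbolic three-space, in the coordinates of Gaw\k{e}dzki \cite{Ga}, and Lemma \ref{gauge} is a form of the Polyakov--Wiegmann identity \cite{PW}. Coifman--Semmes \cite{CS} and Donaldson \cite{Do} related the corresponding Dirichlet problem to Wiener--Hopf factorization. Pickrell \cite{Pi} identified $\det(1+H_{\bar f}^*H_{\bar f})^{-1}$ with the Szeg\H{o}--Widom constant \cite{Wi} of a loop in $SU(2)$ and wrote it as a product over nonlinear Fourier coefficients. Links between such determinants and the Wess--Zumino--Witten action are familiar in physics. To our knowledge the identity in part I), its use for singular values and traces, and part IV) are new.

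Section \ref{prel} contains the required facts on Lorentz ideals. Part I) is proved in Section \ref{dirichlet}, parts II) and III) in Section \ref{general}, and part IV) in Section \ref{subord}. In Section \ref{domains} we specialize to Riemann maps and identify the constant in Connes' trace theorem.

\section{Lorentz ideals and counting functions}\label{prel}

\subsection{Operator ideals}\label{ideals}

For a bounded operator $T$ on a Hilbert space, $\mu_1(T)\geq\mu_2(T)\geq\dots$ are its approximation numbers and $S_T(t):=\sum_{k\leq t}\mu_k(T)$. Throughout, $\psi:[0,\infty)\to[0,\infty)$ is increasing, concave and unbounded, $\psi(0)=0$, and $\psi(t^\alpha)/\psi(t)$ has a finite limit as $t\to\infty$ for every $\alpha>1$. The further condition on $\|\psi'\|_p$ imposed in \cite{GU} is not needed. The function $\psi\circ\exp$ is then regularly varying \cite[Section 1.4]{BGT}. Hence there is a $k_\psi\geq0$ with
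\begin{equation}\label{regvar}
\lim_{t\to\infty}\frac{\psi(t^\alpha)}{\psi(t)}=\alpha^{k_\psi}\quad\mbox{for all }\alpha>0,
\end{equation}
and $\psi(t)=O(t^\eta)$ as $t\to\infty$ for every $\eta>0$.

The ideal $\mathcal M_\psi$ consists of those $T$ for which the norm $\sup_{n\geq1}S_T(n)/\psi(n)$ is finite. We write $\mathcal M_{\psi,0}$ for the closure of the finite rank operators, and $T\in\mathcal M_\psi^{(p)}$ if $|T|^p\in\mathcal M_\psi$. For $0\leq T\in\mathcal M_\psi$ one has
\begin{equation}\label{dist}
\mathrm d_{\mathcal M_\psi}(T,\mathcal M_{\psi,0})=\limsup_{t\to\infty}\frac{S_T(t)}{\psi(t)}.
\end{equation}
Here ``$\geq$'' is the triangle inequality, and ``$\leq$'' follows by removing the $n$ largest eigenvalues and letting $n\to\infty$; compare \cite[Lemma 2.3]{GU}.

An extended limit $\omega$ is a state on $L^\infty(0,\infty)$ that vanishes on functions tending to $0$ at infinity. It is exponentiation invariant if $\lim_{t\to\omega}x(t^\alpha)=\lim_{t\to\omega}x(t)$ for all $\alpha>0$. For such $\omega$, the formula
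$$\Tr_{\omega,\psi}(T):=\lim_{t\to\omega}\frac{S_T(t)}{\psi(t)},\qquad 0\leq T\in\mathcal M_\psi,$$
extends to a trace on $\mathcal M_\psi$ \cite[Proposition 1.12]{GS}. We write $\Tr_\omega$ when $\psi(t)=\log(1+t)$.

\subsection{A technical result on Dixmier traces}

Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous and positive on $(0,\infty)$. We call $\Phi$ a \emph{profile} if, for some $\delta\in(0,1)$ and $C>0$,
$$\Phi(x)\leq C\min(x^{1+\delta},x^{1-\delta})\quad\mbox{and}\quad\int_0^\infty\Phi(x)\frac{\mathrm dx}{x^2}=1.$$
The next lemma is in the spirit of the heat kernel formulas in \cite{GS,LSZ}.

\begin{lem}\label{cutoff}
Let $\Phi$ be a profile and let $T\geq0$ be bounded. Put $a_k:=\mu_k(T)$ and $Q(t):=\int_0^t\sum_k\Phi(\tau a_k)\tau^{-2}\dd\tau$.
\begin{enumerate}
\item[(i)] $Q(\infty)=\sum_ka_k$, and $T\in\mathcal M_\psi$ if and only if $Q(t)=O(\psi(t))$.
\item[(ii)] If $T\in\mathcal M_\psi$, then $Q/\psi$ and $S_T/\psi$ have the same upper limit, the same lower limit, and the same value under every exponentiation invariant extended limit.
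\item[(iii)] If $a_k=O(1/k)$, then $Q(t)-S_T(t)=O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\chi(x):=\int_0^x\Phi(y)y^{-2}\dd y$. This function increases from $0$ to $1$ and satisfies $\chi(x)\leq C'x^\delta$ and $1-\chi(x)\leq C'x^{-\delta}$. We have $Q(t)=\sum_ka_k\chi(ta_k)$, so $Q(\infty)=\sum_ka_k$. Separating the terms with $a_k<1/t$ gives $S_T(t)\leq1+Q(t)/\chi(1)$. Thus $Q=O(\psi)$ implies $T\in\mathcal M_\psi$.

Conversely, let $T\in\mathcal M_\psi$. Then $a_k\leq S_T(k)/k=O(k^{\eta-1})$ for all $\eta>0$. For $\epsilon\in(0,1)$ and small $\eta$,
\begin{align*}
\sum_{k>t^{1+\epsilon}}a_k\chi(ta_k)&\leq C't^{\delta}\sum_{k>t^{1+\epsilon}}a_k^{1+\delta}=O(t^{4\eta-\epsilon\delta}),\\
\sum_{k\leq t^{1-\epsilon}}a_k(1-\chi(ta_k))&\leq C't^{-\delta}\sum_{k\leq t^{1-\epsilon}}a_k^{1-\delta}=O(t^{\eta-\epsilon\delta}).
\end{align*}
Choosing $4\eta<\epsilon\delta$, we get
$$S_T(t^{1-\epsilon})-o(1)\leq Q(t)\leq S_T(t^{1+\epsilon})+o(1).$$
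Together with \eqref{regvar}, this completes the proof of (i). Let $L$ be any of the three functionals in (ii). It is invariant under $t\mapsto t^\alpha$, so \eqref{regvar} yields
$$(1-\epsilon)^{k_\psi}L(S_T/\psi)\leq L(Q/\psi)\leq(1+\epsilon)^{k_\psi}L(S_T/\psi).$$
Letting $\epsilon\to0$ proves (ii). Under the hypothesis of (iii), the two estimates above hold with $\epsilon=\eta=0$.
\end{proof}

\section{Hankel operators and the Dirichlet principle}\label{dirichlet}

Let $P:L^2(S^1,\lambda)\to H^2$ be the orthogonal projection onto the Hardy space, and let $\kk_z(w):=(1-\bar zw)^{-1}$ be its reproducing kernel. For $f=\sum a_nz^n$, the operator $H_{\bar f}:=(1-P)\bar fP$ has the matrix $(\bar a_{j+k+1})_{j,k\geq0}$. It is bounded exactly when $f\in BMOA$ \cite{Pe}, and
\begin{equation}\label{HS}
\sum_k\mu_k(f)^2=\sum_nn|a_n|^2=\frac1\pi\int_\D|f'|^2\dd A.
\end{equation}
Passing from $f$ to $f_r$ multiplies the matrix by $r$, and on both sides by the contraction $\mathrm{diag}(r^j)$. Since approximation numbers are lower semicontinuous under strong convergence, it follows that
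\begin{equation}\label{dilate}
\mu_k(f_r)\nearrow\mu_k(f)\quad\mbox{as }r\nearrow1.
\end{equation}

The following theorem contains part I) of Theorem \ref{main}.

\begin{thm}\label{principle}
Let $f\in BMOA$, $s>0$ and $\mu_k=\mu_k(f)$. Then
\begin{equation}\label{infform}
\sum_k\log(1+s\mu_k^2)=E_f(s).
\end{equation}
Moreover, with $\phi$ and $v$ as in \eqref{energy},
\begin{multline}\label{supform}
\sum_k\big(s\mu_k^2-\log(1+s\mu_k^2)\big)\\
=R_f(s):=\sup_{\phi,v}\ \frac1\pi\int_\D\Big(s|f'|^2-|\partial\phi|^2-s\,\e^{2\phi}|f'+\partial v|^2\Big)\dd A.
\end{multline}
\end{thm}

The proof uses two lemmas and an explicit description of the minimizer for polynomial symbols.

\begin{lem}\label{test}
Suppose that $f',g'\in L^2(\D)$. The infimum in \eqref{energy} does not change if we allow all $v\in W_0^{1,2}(\D)$ and all bounded real $\phi\in W_0^{1,2}(\D)$. Moreover,
$$|E_f(s)^{1/2}-E_g(s)^{1/2}|\leq(s/\pi)^{1/2}\|f'-g'\|_{L^2(\D)}.$$
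\end{lem}

\begin{proof}
Approximate $v$ and $\phi$ in $W_0^{1,2}$ by test functions, chosen so that the approximants of $\phi$ are uniformly bounded and converge almost everywhere. The integrals converge by dominated convergence, which proves the first claim. Replacing $\phi$ by $\min(\phi,0)$ does not increase the integral, so we may assume that $\e^{2\phi}\leq1$. The second claim now follows from Minkowski's inequality.
\end{proof}

Let $\mathbb H^3=\{(u,y):u\in\C,\ y>0\}$ carry the metric $(|\mathrm du|^2+\mathrm dy^2)/y^2$. We identify $(u,y)$ with the Hermitian form
\begin{equation}\label{form}
\C^2\ni(a,b)\mapsto y|a|^2+y^{-1}|b-ua|^2.
\end{equation}
In this way $\mathbb H^3$ becomes the set of positive $2\times2$ matrices of determinant one, and $SL_2(\C)$ acts by the orientation preserving isometries $X\mapsto X\cdot G:=G^*XG$. For a smooth map $X=(u,y):\overline\D\to\mathbb H^3$ we put
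$$I(X):=\frac1\pi\int_\D\frac{|\bar\partial y|^2+|\bar\partial u|^2}{y^2}\dd A.$$
The integral in \eqref{energy} is $I(X)$ for $u=\sqrt s\,\overline{(f+v)}$ and $y=\e^{-\phi}$. The group $SL_2(\C[z])$ of polynomial matrices with determinant one acts pointwise on maps $X$.

\begin{lem}\label{gauge}
For $G\in SL_2(\C[z])$, the difference $I(X\cdot G)-I(X)$ depends only on $G$ and on the restriction of $X$ to $S^1$.
\end{lem}

\begin{proof}
The matrices with this property are closed under products. By the Euclidean algorithm, $SL_2(\C[z])$ is generated by $SL_2(\C)$ and the matrices $\left(\begin{smallmatrix}1&0\\q&1\end{smallmatrix}\right)$ with $q\in\C[z]$. By \eqref{form}, the latter act as $(u,y)\mapsto(u-q,y)$. This leaves $I$ unchanged because $\bar\partial q=0$.

It remains to consider a constant $G$. Write $u=u_1+iu_2$ and $\beta:=(2y^2)^{-1}\mathrm du_1\wedge\mathrm du_2$. The Jacobian of $u$ is $|\partial u|^2-|\bar\partial u|^2$, and $|\nabla u|^2=2|\partial u|^2+2|\bar\partial u|^2$. Therefore
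\begin{equation}\label{wzw}
\pi I(X)=\frac14\int_\D\frac{|\nabla y|^2+|\nabla u|^2}{y^2}\dd A-\int_\D X^*\beta.
\end{equation}
The first term is invariant under isometries. Up to sign, $\mathrm d\beta$ is the hyperbolic volume form. So the isometry $G$ changes $\beta$ by a closed form, which equals $\mathrm d\theta$ for some one-form $\theta$ on $\mathbb H^3$. By Stokes' theorem, the second integral changes by $\int_{S^1}X^*\theta$.
\end{proof}

\begin{prop}\label{minimizer}
Let $f$ be a polynomial and $H:=H_{\bar f}$. Among the smooth maps $\overline\D\to\mathbb H^3$ that equal $(\bar f,1)$ on $S^1$, the functional $I$ has a minimizer $(u,\e^{-\phi})$ satisfying
\begin{align}
\e^{\phi(z)}&=(1-|z|^2)\langle(1+H^*H)^{-1}\kk_z,\kk_z\rangle,\label{height}\\
\frac1\pi\int_\D\e^{2\phi}|\bar\partial u|^2\dd A&=\sum_k\frac{\mu_k(f)^2}{1+\mu_k(f)^2}.\label{flux}
\end{align}
\end{prop}

\begin{proof}
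The boundary map $(\bar f,1)$ is a positive definite matrix trigonometric polynomial. By the matrix Fej\'er--Riesz theorem \cite{Ro}, it equals $G^*G$ on $S^1$ for a matrix polynomial $G$ that is invertible in $\D$. The polynomial $\det G$ is unimodular on $S^1$ and has no zeros in $\D$, so it is constant. After multiplying $G$ by a unimodular scalar, we have $G\in SL_2(\C[z])$.

Define $X_0=(u,\e^{-\phi}):=G^*G$ on $\overline\D$. Thus $X_0=\mathbf 1\cdot G$, where $\mathbf1$ is the constant identity matrix. If $X=X_0$ on $S^1$, then $Y:=X\cdot G^{-1}$ equals $\mathbf1$ on $S^1$. Lemma \ref{gauge} gives $I(X)-I(Y)=I(X_0)-I(\mathbf1)$. Since $I(\mathbf 1)=0$ and $I(Y)\geq0$, the map $X_0$ is a minimizer.

Fix $z\in\D$ and $c\in\C$. Multiplication by $G$ is a bijection of $H^2\oplus H^2$. The least squared norm of an element of that space with the value $w\in\C^2$ at $z$ is $(1-|z|^2)|w|^2$. Using \eqref{form} on $S^1$ and at $z$, we obtain
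\begin{multline*}
\min\big\{\|a\|^2+\|b-\bar fa\|^2:\ a,b\in H^2,\ a(z)=1,\ b(z)=c\big\}\\
=(1-|z|^2)\big(\e^{-\phi(z)}+\e^{\phi(z)}|c-u(z)|^2\big).
\end{multline*}
Now minimize over $c$. The right side becomes $(1-|z|^2)\e^{-\phi(z)}$. On the left, $b$ becomes unconstrained, and we get
$$\min_{a(z)=1}\big(\|a\|^2+\|Ha\|^2\big)=\langle(1+H^*H)^{-1}\kk_z,\kk_z\rangle^{-1}.$$
This proves \eqref{height}.

Let $\xi_k$ be orthonormal eigenvectors of $H^*H$ for its nonzero eigenvalues $\mu_k^2$. They are finite in number and are polynomials. By \eqref{height},
$$\e^{\phi(z)}=1-(1-|z|^2)\sum_k\frac{\mu_k^2}{1+\mu_k^2}|\xi_k(z)|^2.$$
Hence the outer normal derivative of $\phi$ on $S^1$ is $2\sum_k\frac{\mu_k^2}{1+\mu_k^2}|\xi_k|^2$. Varying $\phi$ in $I$ gives the Euler--Lagrange equation $\frac14\Delta\phi=\e^{2\phi}|\bar\partial u|^2$. Integrating it over $\D$ and using Green's formula yields \eqref{flux}.
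\end{proof}

\begin{proof}[Proof of Theorem \ref{principle}]
Suppose first that $f$ is a polynomial, and put $D(s):=\sum_k\mu_k^2/(1+s\mu_k^2)$. Apply Proposition \ref{minimizer} to $\sqrt sf$ and write the minimizer as $(\sqrt s\,\overline{(f+v_s)},\e^{-\phi_s})$. The functions $v_s$ and $\phi_s$ are smooth on $\overline\D$ and vanish on $S^1$. By Lemma \ref{test} they attain $E_f(s)$, and by \eqref{flux},
$$\frac1\pi\int_\D\e^{2\phi_s}|f'+\partial v_s|^2\dd A=D(s).$$
Using the same pair for another parameter $s'$ gives $E_f(s')\leq E_f(s)+(s'-s)D(s)$. Exchanging $s$ and $s'$, we find that
$$(s'-s)D(s')\leq E_f(s')-E_f(s)\leq(s'-s)D(s).$$
Since $D$ is continuous, $E_f'=D$. The pair $\phi=v=0$ shows that $E_f(s)\to0$ as $s\to0$. Integration now gives \eqref{infform}.

If $f'\in L^2(\D)$, approximate $f$ by its Taylor polynomials. The energies converge by Lemma \ref{test}. The Hankel operators converge in Hilbert--Schmidt norm by \eqref{HS}, so the determinants converge too. If $f'\notin L^2(\D)$, the left side of \eqref{infform} is infinite by \eqref{HS}, and so is the right side, because $\phi$ and $v$ have compact support.

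For $f_r$ in place of $f$, the identity \eqref{supform} is the difference of $s$ times \eqref{HS} and \eqref{infform}. The integrand in \eqref{supform} vanishes outside the supports of $\phi$ and $v$. By a change of scale, $R_{f_r}(s)$ is therefore the supremum for $f$ over pairs supported in $r\D$. Hence $R_{f_r}(s)\nearrow R_f(s)$. The left sides converge by \eqref{dilate} and monotone convergence.
\end{proof}

\begin{rem}
By \eqref{wzw}, $2\pi I(X)$ is the Dirichlet energy of $X$ minus twice the signed hyperbolic volume above its image. The conformal critical points of this functional are the surfaces of mean curvature one studied by Bryant \cite{Br}. For $f(z)=z$, the minimizer is the cap of a horosphere given by $y=(1+s)/(1+s|z|^2)$ and $u=\sqrt s\,\bar zy$. Its energy density is $s/(1+s|z|^2)$, and integrating gives $E_f(s)=\log(1+s)$, as Theorem \ref{principle} predicts.
\end{rem}

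\begin{rem}
The principle also detects decay that is too fast for Besov spaces. Suppose that $f'\in L^2(\D)$ and that, for some $v\in W_0^{1,2}(\D)$, the function $f'+\partial v$ is supported in a compact set $K\subset\D$. This is the situation when $\bar f|_{S^1}$ continues holomorphically into the disc away from a compact set. Put $M:=\frac1\pi\|f'+\partial v\|_{L^2}^2>0$. Let $C$ be the infimum of $\frac1{2\pi}\int|\nabla\eta|^2\dd A$ over real $\eta\in C_c^\infty(\D)$ with $\eta=1$ on $K$. The choice $\phi=-L\eta$ gives
$$\log\big(s^n\mu_1^2\cdots\mu_n^2\big)\leq E_f(s)\leq\tfrac12CL^2+sM\e^{-2L}.$$
With $L=2n/C$ and $s=n\e^{2L}/M$, this becomes $\mu_1\cdots\mu_n\leq(\e M/n)^{n/2}\e^{-n^2/C}$. This is a non-asymptotic form of the estimate of Parfenov \cite{Pa} and Prokhorov \cite{Pr} behind their solution of Gonchar's conjecture on rational approximation.
\end{rem}

\section{The general case $p>0$}\label{general}

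We now pass from determinants to traces. Write $q:=p/2$ and $\mu_k=\mu_k(f)$.

\begin{prop}\label{profiles}
For $f\in BMOA$ it holds that $N_{f,p}(t)=\sum_k\Phi_p(t\mu_k^p)$, where $\Phi_p$ is the profile
$$\Phi_p(x):=\begin{cases}\dfrac{\sin\pi q}{\pi}\log(1+x^{1/q}),&p<2,\\[3mm]
\dfrac{\Gamma(m)}{\Gamma(1+q)\Gamma(m-q)}\left(\dfrac{x^{1/q}}{1+x^{1/q}}\right)^m,&p\geq2.\end{cases}$$
\end{prop}

\begin{proof}
For $p<2$, the identity is \eqref{infform}. For $p\geq2$, the sequence $(\mu_k(f_r)^2)_k$ is summable, so \eqref{infform} for $f_r$ can be differentiated termwise:
$$(-1)^{m-1}s^mE_{f_r}^{(m)}(s)=\Gamma(m)\sum_k\left(\frac{s\mu_k(f_r)^2}{1+s\mu_k(f_r)^2}\right)^m.$$
Let $r\nearrow1$ and use \eqref{dilate}. The growth bounds for a profile hold because $q<1$ in the first case and $q<m$ in the second. After the substitution $x=y^q$, the normalization follows from
$$q\int_0^\infty\frac{\log(1+y)}{y^{1+q}}\dd y=\frac{\pi}{\sin\pi q},\qquad
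q\int_0^\infty\frac{y^{m-q-1}}{(1+y)^m}\dd y=\frac{\Gamma(1+q)\Gamma(m-q)}{\Gamma(m)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of parts II) and III) of Theorem \ref{main}]
Part II) follows from Proposition \ref{profiles}, Lemma \ref{cutoff} for $T=|H_{\bar f}|^p$, and \eqref{dist}.

For part III) we may assume that $H_{\bar f}$ is compact, since otherwise both statements fail. Put $U(y):=\#\{k:\mu_k^2\geq1/y\}$. The Weyl law is equivalent to $U(y)/y^q\to c$. With $m=\lfloor q\rfloor+1$, we have
$$\sum_k\left(\frac{s\mu_k^2}{1+s\mu_k^2}\right)^m=s^m\int_0^\infty\frac{\mathrm dU(y)}{(s+y)^m}.$$
Karamata's theorem for Stieltjes transforms \cite[Theorem 1.7.4]{BGT} states that $U(y)/y^q\to c$ if and only if this expression is asymptotic to $c\,\Gamma(1+q)\Gamma(m-q)s^q/\Gamma(m)$. For $p\geq2$, this is the assertion. For $p<2$, the expression equals $sE_f'(s)$, and $E_f'$ is decreasing. By the monotone density theorem \cite[Theorem 1.7.2]{BGT}, $s^{1-q}E_f'(s)\to c\pi q/\sin\pi q$ if and only if $s^{-q}E_f(s)\to c\pi/\sin\pi q$.
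\end{proof}

\begin{cor}\label{measurable}
Let $\psi(t)=\log(1+t)$ and $H_{\bar f}\in\mathcal M_\psi^{(p)}$.
\begin{enumerate}
\item[A)] All Dixmier traces defined by dilation invariant extended limits agree on $|H_{\bar f}|^p$ if and only if $Q_{f,p}(t)/\log t$ converges as $t\to\infty$.
\item[B)] If $\mu_k(f)=O(k^{-1/p})$, the trace formula in part II) holds for every extended limit $\omega$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{LSS} (see also \cite[Chapter 9]{LSZ}), these traces agree on a positive operator $T$ if and only if $S_T(t)/\log t$ converges. So A) follows from Lemma \ref{cutoff}(ii). Part B) is Lemma \ref{cutoff}(iii).
\end{proof}

\begin{rem}
For $2<p<4$ no derivatives are needed. The function $\frac{|\sin\pi q|}{\pi}(x^{1/q}-\log(1+x^{1/q}))$ is then a profile. By \eqref{supform}, part II) remains true with $N_{f,p}(t)$ replaced by $\frac{|\sin\pi q|}{\pi}R_f(t^{2/p})$. In this range, test functions give lower bounds for the trace.
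\end{rem}

\begin{rem}
When $f'\in L^2(\D)$, Theorem \ref{principle} gives $E_f(s)=\sum_{j\geq1}(-1)^{j-1}j^{-1}s^j\,\Tr(|H_{\bar f}|^{2j})$ for small $s$. The three identities \eqref{juw} thus compute the first three Taylor coefficients of the energy.

The restriction to holomorphic symbols is harmless. Any $g\in BMO$ can be written as $g=\bar f_1+f_2$ with $f_1,f_2\in BMOA$. With $F=2P-1$, the singular values of $[F,g]$ are twice those of $H_{\bar f_1}\oplus H_{\bar f_2}$.
\end{rem}

\section{Subordination}\label{subord}

Put $K_n(f):=\sum_{k\leq n}\mu_k(f)^2$. For a single map $Z$, part IV) of Theorem \ref{main} says that $K_n(f\circ Z)\leq K_n(f)$. The case $n=1$ follows from Nehari's theorem and the maximum principle, and the limit $n\to\infty$ follows from \eqref{HS}. The singular values do not decrease one by one, since $f(z)=z$ gives an operator of rank one while $f\circ Z$ in general does not. We prove the inequality by the classical device of differentiating along a Loewner chain.

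Consider the symmetric bilinear form
$$B_f(\xi,\eta):=\langle H_{\bar f}\xi,\bar z\bar\eta\rangle=\int_{S^1}\bar f\,z\,\xi\eta\dd\lambda=\frac1{2\pi i}\oint_{S^1}\bar f\,\xi\eta\dd z,\qquad\xi,\eta\in H^2.$$
For orthonormal $e_1,\dots,e_n$, Ky Fan's maximum principle gives
\begin{equation}\label{kyfan}
\sum_{k\leq n}|B_f(e_k,e_k)|^2\leq\sum_{k\leq n}\|H_{\bar f}e_k\|^2\leq K_n(f).
\end{equation}
For an automorphism $\gamma$ of $\D$, the operator $U_\gamma\xi:=(\gamma')^{1/2}\,\xi\circ\gamma$ is unitary on $H^2$, and
\begin{equation}\label{moebius}
B_{f\circ\gamma}(U_\gamma\xi,U_\gamma\eta)=B_f(\xi,\eta).
\end{equation}
In particular, $\mu_k(f\circ\gamma)=\mu_k(f)$.

Let $g$ be holomorphic near $\overline\D$ and $\mu_k=\mu_k(g)$. The entries of the Hankel matrix decay exponentially, so $\sum\mu_k<\infty$. Takagi's factorization of a compact symmetric form provides orthonormal vectors $\xi_k$ with
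\begin{equation}\label{takagi}
B_g(\xi,\eta)=\sum_k\mu_k\langle\xi,\xi_k\rangle\langle\eta,\xi_k\rangle.
\end{equation}
Here and below, the $\xi_k$ are indexed only by those $k$ with $\mu_k>0$. They lie in the range of the Hankel matrix, so they are holomorphic near $\overline\D$. Taking $\xi=\eta=\kk_z$ in \eqref{takagi} gives $g'=\sum_k\mu_k\xi_k^2$, with convergence in $L^1(S^1)$.

\begin{lem}\label{infinitesimal}
Let $g$ and $h$ be holomorphic near $\overline\D$, with $\re h\geq0$ on $S^1$, and put $\dot g:=zhg'$. Then for every $n$,
$$\re\sum_{k\leq n}\mu_kB_{\dot g}(\xi_k,\xi_k)\geq0.$$
\end{lem}

\begin{proof}
All integrals are over $S^1$ with respect to $\lambda$. Put $G:=\sum_{k\leq n}\mu_k\xi_k^2$. The quantity in question equals
$$\re\int hg'\bar G=\int(\re h)|G|^2+\sum_{k\leq n<j}\mu_j\mu_k\re\int h\,(\xi_j\bar\xi_k)^2.$$
The first term is nonnegative. Fix $k\leq n<j$, and put $w:=\xi_j\bar\xi_k$ and $\kappa:=\mu_j/\mu_k\in(0,1]$. We use a relation between Schmidt vectors that goes back to Adamyan--Arov--Krein \cite{AAK}. For $i\geq0$ we have $B_g(\xi_k,z^i\xi_j)=B_g(\xi_j,z^i\xi_k)$. By \eqref{takagi}, this says that
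$$\mu_k\,\hat w(-i)=\mu_j\,\overline{\hat w(i)}.$$
Also $\hat w(0)=0$ by orthogonality. Hence $w=b+\kappa\bar b$, where $b:=Pw$ is bounded and $b(0)=0$.

We have $w^2=b^2+2\kappa|b|^2+\kappa^2\bar b^2$ and $\int hb^2=0$. The latter also gives $\int h\bar b^2=2\int(\re h)\bar b^2$. Therefore
$$\re\int hw^2=2\kappa\int(\re h)\big(|b|^2+\kappa\re b^2\big)\geq0.\qedhere$$
\end{proof}

\begin{prop}\label{onedomain}
If $f\in BMOA$ and $Z:\D\to\D$ is univalent, then $K_n(f\circ Z)\leq K_n(f)$ for all $n$.
\end{prop}

\begin{proof}
Recall that $BMOA$ is invariant under composition with self-maps of $\D$. By \eqref{moebius} we may assume that $Z(0)=0$ and $Z'(0)=\e^{-T}$ with $T\geq0$. By \eqref{dilate} we may replace $Z(z)$ by $Z(\rho z)$ with $\rho<1$. Then $Z(\D)$ is a Jordan domain whose closure lies in $\D$.

Map $\D\setminus\overline{Z(\D)}$ conformally onto a round annulus. The preimages of the concentric circles bound a continuous increasing family of Jordan domains leading from $Z(\D)$ to $\D$. Their Riemann maps $Z_t$, normalized and parametrized by $Z_t(0)=0$ and $Z_t'(0)=\e^{t-T}$, form a Loewner chain with $Z_0=Z$ and $Z_T(z)=z$. By Loewner's theorem \cite[Section 6.1]{Po}, $Z_t$ is Lipschitz in $t$, locally uniformly in $\D$. Moreover, for almost every $t$ we have $\partial_tZ_t=zh_tZ_t'$, where $h_t$ is holomorphic in $\D$ and $\re h_t>0$.

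Fix $r<1$ and put $g_t(z):=f(Z_t(rz))$. These functions are holomorphic near $\overline\D$ and Lipschitz in $t$ in the supremum norm on $\overline\D$. For almost every $t$ they satisfy $\partial_tg_t(z)=zh_t(rz)g_t'(z)$. In particular, $t\mapsto K_n(g_t)$ is Lipschitz. Choose a $t$ at which both $g_t$ and $K_n(g_t)$ are differentiable and the equation holds, and let $\mu_k,\xi_k$ be as in \eqref{takagi} for $g_t$. By \eqref{kyfan},
$$K_n(g_\tau)\geq\sum_{k\leq n}\big(2\mu_k\re B_{g_\tau}(\xi_k,\xi_k)-\mu_k^2\big)\quad\mbox{for all }\tau,$$
with equality at $\tau=t$. The two sides therefore have the same derivative at $t$, and it is nonnegative by Lemma \ref{infinitesimal}. We conclude that $K_n((f\circ Z)_r)\leq K_n(f_r)$. Now let $r\nearrow1$.
\end{proof}

\begin{proof}[Proof of part IV) of Theorem \ref{main}]
By \eqref{dilate} we may assume that the $Z_j$ are univalent near $\overline\D$, and that the sets $Z_j(\overline\D)$ are pairwise disjoint and contained in $\D$. Join these sets by $l-1$ disjoint smooth arcs to form a continuum $L\subset\D$ with connected complement and with interior $\bigcup_jZ_j(\D)$. Using level curves of the Green function of the complement, choose Jordan domains $\Omega_\nu$ that decrease to $L$, with $\overline{\Omega_1}\subset\D$. Let $W_\nu:\D\to\Omega_\nu$ be Riemann maps. The functions $g_\nu:=f\circ W_\nu$ are uniformly bounded.

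The kernel of $(\Omega_\nu)$ with respect to $Z_j(0)$ is $Z_j(\D)$. By Carath\'eodory's kernel theorem, there are automorphisms $\gamma_{j,\nu}$ of $\D$ such that $W_\nu(\gamma_{j,\nu}(0))=Z_j(0)$ and $W_\nu\circ\gamma_{j,\nu}\to Z_j$ locally uniformly. Let $\xi_{j,k}$, $k\leq n_j$, be the vectors from \eqref{takagi} for $f\circ Z_j$, and put $e_{j,k}^\nu:=U_{\gamma_{j,\nu}}^{-1}\xi_{j,k}$. The functions $g_\nu\circ\gamma_{j,\nu}$ converge to $f\circ Z_j$ weak-$*$ in $L^\infty(S^1)$. Hence \eqref{moebius} gives
\begin{equation}\label{diagonal}
B_{g_\nu}(e_{j,k}^\nu,e_{j,k}^\nu)=B_{g_\nu\circ\gamma_{j,\nu}}(\xi_{j,k},\xi_{j,k})\longrightarrow\mu_k(f\circ Z_j).
\end{equation}

For $i\neq j$, the points $\gamma_{i,\nu}^{-1}\gamma_{j,\nu}(0)$ tend to $S^1$. Indeed, a cluster point $w\in\D$ would satisfy $Z_i(w)=Z_j(0)$. Moreover, $U_\gamma\to0$ weakly as $|\gamma(0)|\to1$, because $\gamma'\to0$ pointwise. It follows that the Gram matrix of the vectors $e_{j,k}^\nu$ tends to the identity. The Gram--Schmidt process changes these vectors by $o(1)$, and the forms $B_{g_\nu}$ are uniformly bounded, so \eqref{diagonal} persists for the orthonormalized vectors. With $n=n_1+\dots+n_l$, inequality \eqref{kyfan} and Proposition \ref{onedomain} give
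$$\sum_jK_{n_j}(f\circ Z_j)\leq\liminf_{\nu\to\infty}K_n(g_\nu)\leq K_n(f).\qedhere$$
\end{proof}

\begin{cor}\label{bracketing}
Let $f\in BMOA$, and let $Z_j:\D\to\D$ be a finite or countable family of univalent maps with pairwise disjoint images. Put $T:=\bigoplus_jH_{\overline{f\circ Z_j}}$, and let $\omega$ be an exponentiation invariant extended limit.
\begin{enumerate}
\item[A)] If $p\geq2$ and $H_{\bar f}\in\mathcal M_\psi^{(p)}$, then $T\in\mathcal M_\psi^{(p)}$ and
$$\Tr_{\omega,\psi}(|T|^p)\leq\Tr_{\omega,\psi}(|H_{\bar f}|^p).$$
\item[B)] If $p<2$, the images cover $\D$ up to a null set, and $T\in\mathcal M_\psi^{(p)}$, then $H_{\bar f}\in\mathcal M_\psi^{(p)}$ and
$$\Tr_{\omega,\psi}(|H_{\bar f}|^p)\leq\Tr_{\omega,\psi}(|T|^p).$$
\end{enumerate}
The same inequalities hold for the operator trace.
\end{cor}

\begin{proof}
Part IV), applied to finite subfamilies, says that $(\mu_k(T)^2)_k$ is weakly majorized by $(\mu_k(f)^2)_k$. Weak majorization is preserved by the increasing convex function $x^{p/2}$, which proves A).

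In B) the operator $T$ is Hilbert--Schmidt, so $f'\in L^2(\D)$ by \eqref{HS}. The integral in \eqref{energy} is conformally invariant. Transplant nearly optimal pairs for $f\circ Z_1,\dots,f\circ Z_l$ to their images and extend them by zero. This gives
$$E_f(s)\leq\sum_{j\leq l}E_{f\circ Z_j}(s)+\frac s\pi\int_{\D\setminus\bigcup_{j\leq l}Z_j(\D)}|f'|^2\dd A.$$
Letting the subfamily exhaust the family and using \eqref{infform}, we get $E_f(s)\leq\sum_k\log(1+s\mu_k(T)^2)$. Now apply Lemma \ref{cutoff} with the profile $\Phi_p$ to both operators.
\end{proof}

\begin{rem}
The exponent $2$ in part IV) cannot be lowered. Take $f(z)=z$ and fill $\D$, up to a null set, with infinitely many disjoint discs of radii $r_j$. The operator $T$ has the singular values $r_j$, and $\sum r_j^2=1$. Hence $\sum r_j^p>1=\Tr(|H_{\bar f}|^p)$ for every $p<2$.
\end{rem}

\section{The special case of Riemann maps}\label{domains}

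Let $\Omega\subset\C$ be a simply connected domain of finite area, and let $Z:\D\to\Omega$ be a Riemann map. Then $[F,Z]=2H_{\bar Z}^*$ is Hilbert--Schmidt, so only the exponents $p<2$ are of interest. By conformal invariance, $E_Z(s)$ equals
$$E_\Omega(s):=\inf_{\phi,v\in C_c^\infty(\Omega)}\ \frac1\pi\int_\Omega\Big(|\partial\phi|^2+s\,\e^{2\phi}|1+\partial v|^2\Big)\dd A,$$
with $\phi$ real valued. This quantity is defined by the geometry of $\Omega$, with no reference to $Z$.

\begin{thm}\label{connes}
Let $0<p<2$, and let $\omega$ be an exponentiation invariant extended limit.
\begin{enumerate}
\item[(i)] If $[F,Z]\in\mathcal M_\psi^{(p)}$, then
$$\Tr_{\omega,\psi}(|[F,Z]|^p)=\frac{2^p\sin(\pi p/2)}{\pi}\lim_{t\to\omega}\frac1{\psi(t)}\int_0^tE_\Omega(\tau^{2/p})\frac{\mathrm d\tau}{\tau^2}.$$
\item[(ii)] Suppose that disjoint discs of diameters $d_j$ fill $\Omega$ up to a null set and that $\mathrm{diag}(d_j^p)\in\mathcal M_\psi$. Then $[F,Z]\in\mathcal M_\psi^{(p)}$ and
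$$\Tr_{\omega,\psi}(|[F,Z]|^p)\leq\Tr_{\omega,\psi}(\mathrm{diag}(d_j^p)).$$
\item[(iii)] Let $d(z)$ be the distance to $\partial\Omega$, and suppose that the upper inner Minkowski content $M:=\limsup_{\epsilon\to0}\epsilon^{p-2}\,\mathrm{area}\{z\in\Omega:d(z)<\epsilon\}$ is finite. Then $[F,Z]\in\mathcal M^{(p)}_\psi$ for $\psi(t)=\log(1+t)$, and
$$\Tr_\omega(|[F,Z]|^p)\leq\frac{2^{2p-1}\,\Gamma(p)\Gamma(3-p)\sin(\pi p/2)}{\pi^2}\,M.$$
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is part II) of Theorem \ref{main}. For (ii), apply Corollary \ref{bracketing} B) with $f=Z$, choosing $Z_j$ so that $Z\circ Z_j$ is an affine map onto the $j$th disc. The corresponding Hankel operator has rank one and norm $d_j/2$.

For (iii), take $v=0$ and $\phi=-\log(1+cd)$ with $c=2\sqrt s$. This $\phi$ is a bounded function in $W_0^{1,2}(\Omega)$, so it is admissible by Lemma \ref{test}. Since $|\nabla d|\leq1$, we obtain
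\begin{align*}
E_\Omega(s)&\leq\frac{2s}\pi\int_\Omega\frac{\mathrm dA}{(1+cd)^2}=\frac{2s}{\pi}\int_0^\infty\mathrm{area}\{d<\epsilon\}\,\frac{2c\dd\epsilon}{(1+c\epsilon)^3}\\
&\leq\frac{2^{p-1}}{\pi}\,\Gamma(p)\Gamma(3-p)\,(M+o(1))\,s^{p/2}\qquad\mbox{as }s\to\infty.
\end{align*}
Both claims now follow from part II) of Theorem \ref{main}.
\end{proof}

\begin{rem}
The trace theorems of \cite{CSZ,CMSZ} have the form
$$\Tr_\omega\big((a\circ Z)\,|[F,Z]|^p\big)=c\int_{\partial\Omega}a\dd\nu,\qquad a\in C(\partial\Omega).$$
Here $p\in(1,2)$ is the Hausdorff dimension of $\partial\Omega$, and $\nu$ is the $p$-dimensional conformal probability measure. Taking $a=1$ shows that the constant $c$ is given by Theorem \ref{connes}(i). In these examples $\mu_k([F,Z])=O(k^{-1/p})$, so by Corollary \ref{measurable} B) the formula is valid for every Dixmier trace.
\end{rem}

\end{document}
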